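\documentclass{amsart}
\usepackage{amssymb}

\title{The Mann--Su and Jordan theorems for homotopy coherent actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\longto}{\longrightarrow}
\renewcommand{\:}{\colon}

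\begin{document}

\begin{abstract}
We prove that an elementary abelian $p$-group acting faithfully and
homotopy coherently on a simply connected finite complex~$X$ has rank
bounded by an explicit homological invariant of~$X$, and that the mod~$p$
cohomology of $B\Aut_1(X)$ has finite transcendence degree.  We also show
that all of the simple groups $PSL_2(p)$ act faithfully on~$S^3$ in this
sense, while only finitely many other nonabelian finite simple groups act
faithfully on any given~$X$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simply connected finite CW complex, let $\Aut(X)$ be the
topological monoid of its self-homotopy equivalences, and let $G$ be a
finite group.  A homotopy coherent action, or briefly a \emph{homotopy
action}, of $G$ on~$X$ is a map
$$
\phi \: BG \longto B\Aut(X) \,.
$$
It amounts to a fibration over $BG$ with fiber~$X$, or to a $G$-space,
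usually of infinite dimension, with the homotopy type of~$X$.  We call the
action \emph{trivial} if $\phi$ is null-homotopic, and \emph{faithful}
if no nontrivial subgroup acts trivially.  An effective smooth action
on a closed connected manifold is faithful in this sense, because the
fibration over $BC_p$ determines the mod~$p$ cohomology of the
$C_p$-fixed points~\cite{DW91}.

Two finiteness theorems govern the finite groups that act effectively on
a compact manifold.  Mann and Su~\cite{MS63} bounded the rank of the
elementary abelian ones.  Csik{\'o}s, Pyber and Szab{\'o}~\cite{CPS22},
proving Ghys' conjectural extension of Jordan's theorem on linear groups,
showed that all of them have nilpotent subgroups of bounded index.  In
particular, only finitely many are nonabelian and simple.  The proofs use
the local structure of a manifold near a fixed point, which is not
available for homotopy actions.  Indeed, even smooth fiber bundles
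over~$BG$ need not come from actions, by recent work of
Krannich--Randal-Williams~\cite{KRW26} and
Kang--Park--Taniguchi~\cite{KPT26}.  To our knowledge it has been open
whether these finiteness properties belong to the homotopy type of~$X$.
We show that the rank bound does, and that the finiteness of the set of
simple groups does with exactly one family of exceptions.

For a prime~$p$ let
$$
w_p(X) = \sum_{i\ge1} (i+1) \dim H^i(X; \bF_p) \,,
$$
and define $w_0(X)$ in the same way using rational coefficients.  Let
$t_p(X)$ be the number of summands when the prime-to-$p$ torsion in
$H_*(X; \bZ)$ is written as a sum of cyclic groups of prime power order.
Both $w_p(X)$ and $t_p(X)$ are bounded independently of~$p$.

\begin{theorem} \label{thm:rank}
Let $X$ be a simply connected finite CW complex, with a homotopy action
of an elementary abelian $p$-group~$V$.  Then the action is trivial on a
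subgroup $K \subset V$ with
$$
\rk(V/K) \le w_p(X) + t_p(X) \,.
$$
In particular, if the action is faithful then the rank of~$V$ is at most
$w_p(X) + t_p(X)$.  The term $t_p(X)$ can be omitted if $V$ acts trivially
on the prime-to-$p$ torsion in $H_*(X; \bZ)$.
\end{theorem}

We prove this in Section~\ref{sec:elemabel}.  The bound is attained for
all spheres when $p=2$, see Remark~\ref{rem:sharp}.  The new point is
that the weighted sum $\sum_i (i+1) b_i$ of the Betti numbers of the
homotopy fixed points can replace the dimension of a fixed submanifold.
It decreases as the subgroup grows, and along a suitable chain of
subgroups each decrease is at least as large as the gain in rank.

For free actions on finite complexes, homotopy invariant rank bounds are
due to Browder~\cite{Bro83}, Carlsson~\cite{Car83} and Baumgartner,
cf.~\cite{AP93}.  Grodal and Smith~\cite{GS} have announced a
classification of homotopy actions on spheres.  The Smith theory of
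homotopy actions on which we rely was created by Lannes~\cite{Lan92}
and Dwyer--Wilkerson~\cite{DW91}, \cite{DW94}.

Now let $\Aut_1(X) \subset \Aut(X)$ be the identity component, so that
$H^*(B\Aut_1(X); \bF_p)$ is the ring of mod~$p$ characteristic classes for
$X$-fibrations over simply connected spaces.  This ring need not be
finitely generated.  Nonetheless, it satisfies the following analogue of
Quillen's theorem~\cite{Qui71a} on the Krull dimension of the cohomology
of the classifying space of a compact Lie group.  By the transcendence
degree we mean the supremum of the sizes of algebraically independent
sets of homogeneous elements of even degree.

\begin{theorem} \label{thm:trdeg}
Let $X$ be a simply connected finite CW complex.  Then the transcendence
degree of $H^*(B\Aut_1(X); \bF_p)$ is at most $w_p(X)$.  It is equal to
the largest rank of an elementary abelian $p$-group~$V$ that admits a
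faithful homotopy action $BV \to B\Aut_1(X)$.
\end{theorem}

This is proved in Section~\ref{sec:trdeg}, where we also show that
$X$-fibrations over the classifying space of a compact simple Lie group of
rank greater than $w_0(X)$ have vanishing rational characteristic classes.
Our last result is the homotopical form of Jordan's theorem for simple
groups.

\begin{theorem} \label{thm:simple}
(a)
Let $X$ be a simply connected finite CW complex.  Apart from the groups
$PSL_2(p)$ with $p$ prime, only finitely many isomorphism classes of
nonabelian finite simple groups admit a faithful homotopy action on~$X$.

(b)
For every prime $p\ge5$ the group $PSL_2(p)$ admits a faithful homotopy
action on~$S^3$.
\end{theorem}

Hence Ghys' conjecture fails for homotopy actions.  The proof occupies
Sections~\ref{sec:hyperplanes} and~\ref{sec:simple}.  Part~(a) depends on
the classification of the finite simple groups.  Part~(b) is an
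application of Sullivan's method~\cite{Sul74} of working one prime at a
time, and is of the kind treated in~\cite{GS}.  We include it to show that
the exception in~(a) is necessary.

All of these results concern fibrations.  They do not constrain smooth
bundles over $BG$ that are fiber homotopically trivial.

\section{Towers of homotopy fixed points}

Fix a prime~$p$.  Chains and cohomology have coefficients in~$\bF_p$ unless
others are displayed, and spaces are simplicial sets.  We represent a
given homotopy action of the finite group~$G$ by an action on a Kan
complex, still denoted~$X$.  Call a space \emph{$p$-finite} if it has
finitely many components, each with finitely many nontrivial homotopy
groups, all of which are finite $p$-groups.

Let $X_n$ be the $n$-th Postnikov section of the $n$-th stage in the
Bousfield--Kan $\bF_p$-tower of~$X$.  The construction is functorial, so
$\{X_n\}$ is a tower of $G$-spaces under~$X$.  By~\cite[Ch.~I, III]{BK72}
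each $X_n$ is $p$-finite, $\holim_n X_n \simeq X^\wedge_p$ and
$\colim_n H^*(X_n) \cong H^*(X)$.

\begin{definition}
Let $Y = \{Y_n\}$ be the tower of $G$-spaces
$$
Y_n = \Map(EG, X_n) \,.
$$
For $W \subset G$ let $Y^W = \{Y_n^W\}$ be the tower of fixed points,
so that $Y_n^W = X_n^{hW}$.  For any tower of spaces $Z = \{Z_n\}$ we write
$$
H^*(Z) = \colim_n H^*(Z_n)
$$
for its continuous cohomology, and similarly for relative cohomology and
Borel cohomology.
\end{definition}

This is the profinite point of view of Morel~\cite{Mor96}.  Long exact
sequences and Serre spectral sequences pass to the colimit.  In particular
$H^*_W(Y) \cong H^*_W(X)$ for each $W \subset G$.  If $W$ is a $p$-group
then $Y_n^W$ is $p$-finite, by obstruction theory.  If $W$ is normal in
$V \subset G$ then the canonical map $Y_n^V \to (Y_n^W)^{h(V/W)}$ is an
equivalence.

For an elementary abelian $p$-group~$Q$ let
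$$
e_Q = \prod_{0 \ne x \in H^1(BQ)} \beta(x) \,,
$$
and let $\Fix$ be the left adjoint of the functor $H^*(BQ) \otimes (-)$
from unstable modules over the Steenrod algebra to unstable
$H^*(BQ)$-modules.

\begin{theorem}[\cite{Lan92}, \cite{DW91}, \cite{LZ95}] \label{thm:LDW}
(a)
If $Z$ is a $p$-finite space with a $Q$-action, then the natural map
$H^*_Q(Z) \to H^*(BQ) \otimes H^*(Z^{hQ})$ is adjoint to an isomorphism
$\Fix H^*_Q(Z) \cong H^*(Z^{hQ})$.

(b)
If the unstable $H^*(BQ)$-module $M$ is finitely generated over
$H^*(BQ)$, then the unit $M \to H^*(BQ) \otimes \Fix M$ becomes an
isomorphism after inverting~$e_Q$.
\end{theorem}

Part~(a) is Lannes' calculation of the cohomology of mapping spaces,
applied to the $p$-finite space $Z_{hQ}$.  Part~(b) is the algebraic
localization theorem of Dwyer--Wilkerson and Lannes--Zarati.

\begin{proposition} \label{prop:localization}
Let $W \subset V \subset G$ with $V$ an elementary abelian $p$-group,
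and let $Q = V/W$.

(a)
$H^*(Y^V)$ has finite total dimension.

(b)
$H^*_Q(Y^W, Y^V)$ is finitely generated over $H^*(BQ)$, and is annihilated
by a power of~$e_Q$.
\end{proposition}

\begin{proof}
Suppose that $H^*(Y^W)$ has finite total dimension.  Then $M = H^*_Q(Y^W)$
is finitely generated over $H^*(BQ)$, by the Serre spectral sequence.
Since $\Fix$ preserves colimits, Theorem~\ref{thm:LDW}(a) identifies the
unit for~$M$ with the restriction map
$$
H^*_Q(Y^W) \longto H^*_Q(Y^V) = H^*(BQ) \otimes H^*(Y^V) \,.
$$
By Theorem~\ref{thm:LDW}(b) it becomes an isomorphism after
inverting~$e_Q$.  Hence the free module $H^*(BQ)[e_Q^{-1}] \otimes H^*(Y^V)$
is finitely generated, and (a) and~(b) follow.  The supposition holds for
$W = 1$.  This proves~(a) for every elementary abelian $p$-subgroup,
so the supposition holds for all~$W$.
\end{proof}

The towers also recognize trivial actions.

\begin{proposition} \label{prop:trivial}
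Let $K \subset G$ be a $p$-subgroup with $H^*(Y, Y^K) = 0$, and let
$K_0 \subset K$ be a subgroup that acts trivially on the prime-to-$p$
torsion in $H_*(X; \bZ)$.  Then the homotopy action of $K_0$ on~$X$
is trivial.
\end{proposition}

\begin{proof}
Consider the map
$$
\colim_n \Map(Y_n, T) \longto \colim_n \Map(Y_n^K, T) \,.
$$
By assumption it is an equivalence for $T = K(\bF_p, i)$.  It is then an
equivalence for each connected $p$-finite space~$T$, by induction over a
principal refinement of the Postnikov tower.  The same holds for
disconnected~$T$, since both towers have $H^0 = \bF_p$, so that any map
to~$T$ eventually lands in one component.  By the Yoneda lemma $Y^K \to Y$
is an equivalence of pro-spaces, and
$$
\holim_n Y_n^K \longto \holim_n Y_n \simeq X^\wedge_p
$$
is an equivalence.  This is a $K$-map, and $K$ acts trivially on its
source.  Therefore the completion map $X \to X^\wedge_p$ extends over the
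Borel construction $X_{hK}$, and hence over $E = X_{hK_0}$.

It also follows that $K$ acts trivially on $H_*(X; \bZ/p^k)$ for all~$k$,
hence on $H_*(X; \bZ)$ modulo torsion.  Thus $K_0$ acts trivially on the
torsion subgroup of $H_*(X; \bZ[1/p])$ and on the quotient by that
subgroup.  Its order is invertible in $\bZ[1/p]$, so it acts trivially on
all of $H_*(X; \bZ[1/p])$.  Consequently the fiber inclusion $X \to E$ is a
$\bZ[1/p]$-homology equivalence, and $\Map(E, T) \to \Map(X, T)$ is an
equivalence for $T = X[1/p]$ and for $T = X^\wedge_p[1/p]$.

By the arithmetic square~\cite{Sul74}, $X$ is the homotopy pullback of
$$
X^\wedge_p \longto X^\wedge_p[1/p] \longleftarrow X[1/p] \,.
$$
The space of extensions over~$E$ of the identity map of~$X$ is therefore
equivalent to the space of extensions of $X \to X^\wedge_p$, which is
nonempty.  Any such extension $E \to X$ trivializes the fibration
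$E \to BK_0$.
\end{proof}

\section{Weighted Betti numbers}

Throughout this section $V \subset G$ is an elementary abelian
$p$-subgroup.

\begin{definition}
For $W \subset V$ let
$$
\sigma(W) = \sum_{i\ge0} (i+1) \dim H^i(Y^W) \,.
$$
This is finite by Proposition~\ref{prop:localization}(a), and
$\sigma(1) = w_p(X) + 1$.
\end{definition}

The next lemma is obtained by summing Floyd's inequalities~\cite{Flo52},
\cite[Ch.~III]{Bre72} over all degrees.  We give the argument, since our
spaces are not finite-dimensional.

\begin{lemma} \label{lem:Floyd}
Let $W \subset W' \subset V$ with $C = W'/W$ of order~$p$.

(a)
$\dim H^*_C(Y^W, Y^{W'}) \le \sigma(W) - \sigma(W')$.

(b)
The inequality is strict if $\sigma(W) > \sigma(W') = 0$.

(c)
If $H^*_C(Y^W, Y^{W'}) = 0$ then $H^*(Y^W, Y^{W'}) = 0$.
\end{lemma}

\begin{proof}
Write $Z = Y^W$ and $F = Z^C = Y^{W'}$.  Then $H^*_C(Z, F)$ has finite
total dimension, by Proposition~\ref{prop:localization}(b).  Let $g$
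generate~$C$, and set $\tau = 1-g$ and $\nu = \tau^{p-1}$ in $\bF_p[C]$.
The relative chain complex $C_*(Z_n, F_n)$ consists of free
$\bF_p[C]$-modules.  It is filtered by the images of the powers of~$\tau$,
and each of the $p$ filtration quotients is isomorphic to the complex of
coinvariants, whose linear dual computes $H^*_C(Z_n, F_n)$.  This
implies~(c).

For $\rho \in \{\tau, \nu\}$ let $H^*_\rho$ be the colimit over~$n$ of the
cohomology of the linear dual of $\rho C_*(Z_n) \cong \rho C_*(Z_n, F_n)$.
The same filtration shows that $H^*_\nu \cong H^*_C(Z, F)$, and that
$H^*_\tau$ has finite total dimension.  For $(\rho, \bar\rho)$ equal to
$(\tau, \nu)$ or $(\nu, \tau)$, Smith's short exact sequence
$$
0 \to \bar\rho C_*(Z_n) \oplus C_*(F_n) \longto C_*(Z_n)
	\overset{\rho}\longto \rho C_*(Z_n) \to 0
$$
induces exact sequences
$$
H^k(Z) \longto H^k_{\bar\rho} \oplus H^k(F) \longto H^{k+1}_\rho \,.
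$$
All of these groups vanish for large~$k$, so descending induction gives
\begin{equation} \label{eq:Floyd}
\dim H^k_C(Z, F) \le
	\sum_{i \ge k} \bigl( \dim H^i(Z) - \dim H^i(F) \bigr) \,.
\end{equation}
Summing over $k\ge0$ we obtain~(a).

Suppose that $H^*(F) = 0$, that $H^*(Z) \ne 0$, and that equality holds
in~(a).  Then equality holds in~\eqref{eq:Floyd} for $k=0$, so
$\dim H^0(Z)^C = \dim H^*(Z)$.  Thus $H^*(Z)$ is concentrated in
degree~$0$, with trivial $C$-action, and $H^*_C(Z, F) \cong H^*(BC) \otimes
H^0(Z)$ has infinite dimension.  This contradiction proves~(b).
\end{proof}

\begin{lemma} \label{lem:monotone}
Let $W \subset W' \subset V$.  Then $\sigma(W) \ge \sigma(W')$, with
equality if and only if $H^*(Y^W, Y^{W'}) = 0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:Floyd}(a,c) along a chain of subgroups from $W$
to~$W'$, each of index~$p$ in the next.
\end{proof}

To turn a decrease in $\sigma$ into a bound on rank we use the following
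theorem, due to Carlsson for $p=2$ and to Baumgartner for $p$ odd.  It is
usually stated in a stronger form, with the sum of the Loewy lengths of
the homology modules in place of their total dimension.

\begin{theorem}[\cite{Car83}, \cite{AP93}, \cite{ABIM10}]
\label{thm:perfect}
Let $Q$ be an elementary abelian $p$-group, and let $D$ be a bounded
complex of finitely generated free $\bF_p[Q]$-modules with
$H^*(D) \ne 0$.  Then $\dim H^*(D) \ge \rk(Q) + 1$.
\end{theorem}

\begin{proposition} \label{prop:step}
Let $W \subset V$ be maximal among the subgroups with
$\sigma(W) > \sigma(V)$.  Then
$$
\rk(V/W) \le \sigma(W) - \max\{\sigma(V), 1\} \,.
$$
\end{proposition}

\begin{proof}
Write $Q = V/W$, $Z = Y^W$ and $F = Y^V$.  By Lemma~\ref{lem:monotone} and
the maximality of~$W$ we have $H^*(Z, F) \ne 0$, while $H^*(Z^U, F) = 0$ for
each nontrivial subgroup $U \subset Q$.  For such~$U$ it follows that
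\begin{equation} \label{eq:semifree}
H^*_U(Z, F) \cong H^*_U(Z, Z^U) \,.
\end{equation}

We first show that $H^*_U(Z, F)$ has finite total dimension for every
$U \subset Q$, by induction on the order of~$U$.  For $U = 1$ this follows
from Proposition~\ref{prop:localization}(a).  Let $U \ne 1$, and let
$x \in H^1(BU)$ be a nonzero homomorphism, with kernel~$U'$.  Then
$\beta(x)$ is the Euler class of a one-dimensional complex
representation~$L$, whose unit circle $S(L)$ has two equivariant cells,
both of type $U/U'$.  By the inductive hypothesis the right hand term in
the Gysin sequence
$$
H^{i-2}_U(Z, F) \overset{\beta(x)}\longto H^i_U(Z, F)
	\longto H^i_U(S(L) \times Z, S(L) \times F)
$$
vanishes for large~$i$.  Hence each $\beta(x)$ acts injectively in all
large degrees, and so does each power of~$e_U$.  On the other hand,
$H^*_U(Z, F)$ is finitely generated and annihilated by a power of~$e_U$,
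by~\eqref{eq:semifree} and Proposition~\ref{prop:localization}(b).  It must
therefore have finite total dimension.

Now choose a subgroup $C \subset Q$ of order~$p$, and let
$$
D = \colim_n C^*(EQ \times_C Z_n, EQ \times_C F_n) \,.
$$
This is a bounded below complex of injective $\bF_p[Q/C]$-modules, with
$$
H^*(D) = H^*_C(Z, F) \qquad\text{and}\qquad
H^*(D^{Q/C}) = H^*_Q(Z, F) \,.
$$
Split $D$ as the sum of a contractible complex and a minimal complex~$D'$
of injectives.  The differential of $D'$ vanishes on its socle
$(D')^{Q/C}$, so this socle is isomorphic to $H^*_Q(Z, F)$ and has finite
total dimension.  Thus $D'$ is a bounded complex of finitely generated
free modules.

Moreover, $H^*(D) \ne 0$.  Otherwise \eqref{eq:semifree} and
Lemma~\ref{lem:Floyd}(c) would give $H^*(Z, Z^C) = 0$, and then
$H^*(Z, F) = 0$.  Theorem~\ref{thm:perfect} now shows that
$$
\rk(Q) = \rk(Q/C) + 1 \le \dim H^*_C(Z, Z^C) \,.
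$$
The preimage $W'$ of $C$ in~$V$ satisfies $\sigma(W') = \sigma(V)$, so the
proposition follows from Lemma~\ref{lem:Floyd}(a,b).
\end{proof}

\section{The elementary abelian case}
\label{sec:elemabel}

We keep the notation of the previous section, and add up the inequalities
of Proposition~\ref{prop:step}.

\begin{proposition} \label{prop:chain}
Let $K \subset V$ be maximal among the subgroups with
$\sigma(K) = \sigma(1)$.  Then $\rk(V/K) \le w_p(X)$.
\end{proposition}

\begin{proof}
We prove that
\begin{equation} \label{eq:chain}
\rk(U/K) \le \sigma(1) - \max\{\sigma(U), 1\}
\end{equation}
for $K \subset U \subset V$, by induction on the order of~$U$.  Both sides
are zero for $U = K$.  If $U \ne K$ then $\sigma(K) > \sigma(U)$, so we can
choose a subgroup $W \subset U$ that contains~$K$ and is maximal subject
to $\sigma(W) > \sigma(U)$.  Since $\sigma(W) \ge 1$, the inductive
hypothesis reads $\rk(W/K) \le \sigma(1) - \sigma(W)$.
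Proposition~\ref{prop:step}, applied to~$U$, gives
$\rk(U/W) \le \sigma(W) - \max\{\sigma(U), 1\}$.  The sum of these two
inequalities is~\eqref{eq:chain}.  For $U = V$ its right hand side is at
most $\sigma(1) - 1 = w_p(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take $G = V$, and let $K_1 \subset V$ be maximal with
$\sigma(K_1) = \sigma(1)$.  Then $\rk(V/K_1) \le w_p(X)$ by
Proposition~\ref{prop:chain}, and $H^*(Y, Y^{K_1}) = 0$ by
Lemma~\ref{lem:monotone}.  Let $A$ be the prime-to-$p$ torsion subgroup of
$H_*(X; \bZ)$, and let $K \subset K_1$ be the kernel of the action on~$A$.
By Proposition~\ref{prop:trivial} the homotopy action of~$K$ is trivial.

The $p$-group $K_1/K$ acts faithfully on~$A$, hence also on
$\bigoplus_{\ell \ne p} A/\ell A$, since the orders are coprime.
Diagonalizing the action on each $A/\ell A$ over $\bar\bF_\ell$, we obtain
$\sum_\ell \dim A/\ell A = t_p(X)$ characters of $K_1/K$ whose kernels have
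trivial intersection.  Thus $\rk(K_1/K) \le t_p(X)$.  If $V$ acts trivially
on~$A$ then $K = K_1$.
\end{proof}

\begin{remark} \label{rem:sharp}
The diagonal subgroup $(C_2)^{n+1} \subset O(n+1)$ acts faithfully
on~$S^n$, since each involution in it gives a spherical fibration with a
nonzero Stiefel--Whitney class.  Here $w_2(S^n) = n+1$ and $t_2(S^n) = 0$,
so the bound is attained.  For any~$p$, the group $(C_p)^{bm}$ acts
faithfully by rotations on a wedge of $b$ copies of $S^{2m}$, for which
$w_p = b(2m+1)$.  So the linear growth of the bound, in both the dimension
and the Betti numbers, is necessary at every prime.  We have not
determined the best constant for $p$ odd.
\end{remark}

\section{Transcendence degree}
\label{sec:trdeg}

In this section we write $B = B\Aut_1(X)$.  This is the universal cover of
$B\Aut(X)$, so a map $BV \to B$ is null-homotopic precisely when it defines
a trivial action.  The homotopy groups of~$B$ are finitely generated, since
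$X$ is finite and simply connected.  Let $r$ be the largest rank of an
elementary abelian $p$-group with a faithful homotopy action $BV \to B$.
Such actions are trivial on homology, so $r \le w_p(X)$ by
Theorem~\ref{thm:rank}.

The following is a case of Zabrodsky's lemma, cf.~\cite{Mil84}.

\begin{lemma} \label{lem:Zabrodsky}
Let $V$ be an elementary abelian $p$-group and $\phi \: BV \to B$ a map.
There is a subgroup $K \subset V$ such that $\phi$ factors up to homotopy
through a faithful homotopy action $B(V/K) \to B$.  A subgroup of~$V$ acts
trivially if and only if it is contained in~$K$.
\end{lemma}

\begin{proof}
Suppose that a subgroup~$C$ of order~$p$ acts trivially, and write
$V = C \times V'$.  By Miller's theorem~\cite{Mil84} the inclusion of the
constant maps $X \to \Map(BC, X)$ is an equivalence.  Hence the same is
true with $\Map(X, X)$, or its component $\Aut_1(X) \simeq \Omega B$, in
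place of~$X$.  It follows that $B$ is equivalent, by way of the constant
maps, to the null component of $\Map(BC, B)$.  The adjoint
$BV' \to \Map(BC, B)$ of~$\phi$ lands in that component, so $\phi$ factors
through $B(V/C)$.  Repeating this step gives the first claim, and the
second is a consequence of the first.
\end{proof}

We need three facts about unstable algebras, due respectively to Lannes,
Henn--Lannes--Schwartz and Serre.  In them, $V$ denotes an elementary
abelian $p$-group.

\begin{theorem}[\cite{Lan92}, \cite{HLS93}, \cite{Ser65}]
\label{thm:unstable}
(a)
For a simply connected space~$T$ with cohomology of finite type, homotopy
classes of maps $BV \to T$ correspond bijectively to homomorphisms of
unstable algebras $H^*(T) \to H^*(BV)$.

(b)
A homogeneous element of an unstable algebra is nilpotent if it is sent to
zero by every homomorphism of unstable algebras to every $H^*(BV)$.

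(c)
If a homogeneous ideal in the polynomial ring $H^*(BV)/\sqrt0$ is closed
under the Steenrod powers (squares, for $p=2$), then its zero set in
$V \otimes \bar\bF_p$ is a union of linear subspaces defined over~$\bF_p$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:trdeg}]
Let $a_0, \dots, a_r \in H^*(B)$ be homogeneous of positive even degrees.
We show that they are algebraically dependent.  After raising them to
powers we may assume that they all have the same degree~$d$.  Let
$V_r = (C_p)^r$.  The number of monomials of degree~$N$ in $r+1$ variables
exceeds $\dim H^{dN}(BV_r)$ for large~$N$.  So each $(r+1)$-tuple of
elements of $H^d(BV_r)$ is a zero of some nonzero homogeneous polynomial.
There are only finitely many such tuples.  Let $P$ be the product of one
polynomial for each of them.

By Theorem~\ref{thm:unstable}(a) and Lemma~\ref{lem:Zabrodsky}, every
homomorphism of unstable algebras $H^*(B) \to H^*(BV)$ factors through the
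cohomology of a group of rank at most~$r$, and hence through $H^*(BV_r)$.
It therefore annihilates $P(a_0, \dots, a_r)$.  By
Theorem~\ref{thm:unstable}(b) some power of~$P$ vanishes at
$(a_0, \dots, a_r)$.  Thus the transcendence degree is at most
$r \le w_p(X)$.

Conversely, let $\phi \: BV_r \to B$ be faithful, and let $I$ be the ideal
in $S = H^*(BV_r)/\sqrt0$ generated by the image of $H^{>0}(B)$.  It is
closed under the Steenrod powers.  If its zero set were larger than the
origin, then by Theorem~\ref{thm:unstable}(c) there would be a subgroup~$C$
of order~$p$ such that the image of $H^{>0}(B)$ in $H^*(BC)$ consists of
nilpotent elements.  This image is closed under the Bockstein, so it would
be zero, and $C$ would act trivially by Theorem~\ref{thm:unstable}(a).
Hence $S/I$ has finite dimension, and $S$ is a finite module over the image
of $H^*(B)$.  That image then contains $r$ algebraically independent
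homogeneous elements of even degree, and so does $H^*(B)$.
\end{proof}

\begin{corollary}
Let $\Gamma$ be a compact connected Lie group with simple Lie algebra, of
rank greater than $w_0(X)$.  Then every map $B\Gamma \to B\Aut_1(X)$ induces
zero in reduced rational cohomology.
\end{corollary}

\begin{proof}
Let $T \subset \Gamma$ be a maximal torus, and let $V \subset T$ be the
subgroup of elements of order dividing~$p$.  For all large~$p$ we have
$w_p(X) = w_0(X)$, and $V$ is an irreducible representation of the Weyl
group.  The subgroup $K \subset V$ of Lemma~\ref{lem:Zabrodsky} is then
nontrivial by Theorem~\ref{thm:rank}.  It is invariant under the Weyl
group, so $K = V$.  Since $H^*(BT) \to H^*(BV)$ is injective, the image of
$H^{>0}(B; \bZ)$ in $H^*(BT; \bZ)$ is divisible by every large prime, and so
is zero.  Finally, $H^*(B\Gamma; \bQ)$ injects into $H^*(BT; \bQ)$.
\end{proof}

This restriction is invisible to rational homotopy theory.  For instance,
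the rationalization of $B\Aut_1(S^3)$ is $K(\bQ, 4)$, which receives an
essential map from every such~$B\Gamma$.

\section{Invariant sets of hyperplanes}
\label{sec:hyperplanes}

We return to a homotopy action of an arbitrary finite group~$G$, and now
assume that $p$ is odd.  By a hyperplane in an elementary abelian $p$-group
we mean a subgroup of index~$p$.  The hyperplanes in the next proposition
are a homotopical version of the weights of Borel~\cite{Bor60} and
Chang--Skjelbred~\cite{CS74}.

\begin{proposition} \label{prop:hyperplanes}
Let $V \subset G$ be an elementary abelian $p$-subgroup such that
$H^*_V(X) \to H^*(X)$ is surjective.  Then there is a set $\cH$ of at most
$w_p(X)/2$ hyperplanes in~$V$, invariant under the normalizer $N_G(V)$,
whose intersection~$K$ satisfies $H^*(Y, Y^K) = 0$.  Here $K = V$ if $\cH$
is empty.
\end{proposition}

\begin{proof}
Let $b = \dim H^*(X)$ and let $U \subset V$.  By the Leray--Hirsch theorem
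$H^*_U(Y)$ is free of rank~$b$ over $H^*(BU)$, and $H^*_V(Y) \to H^*_U(Y)$
is surjective.  By Proposition~\ref{prop:localization}(b) the restriction
map
\begin{equation} \label{eq:resU}
H^*_U(Y) \longto H^*_U(Y^U) = H^*(BU) \otimes H^*(Y^U)
\end{equation}
becomes an isomorphism after inverting~$e_U$.  In particular
$\dim H^*(Y^U) = b$.

Write $V = U \times U'$.  The map $H^*_V(Y^U) \to H^*_U(Y^U)$ is the tensor
product of $H^*(BU)$ with $H^*_{U'}(Y^U) \to H^*(Y^U)$.  Its image contains
that of~\eqref{eq:resU}, so it becomes surjective after inverting~$e_U$.
Hence $H^*_{U'}(Y^U) \to H^*(Y^U)$ is surjective, and the Leray--Hirsch
theorem applies to the $V$-action on~$Y^U$ as well.

Let $S = H^*(BV)/\sqrt0$, which is a polynomial ring on generators of
degree~$2$.  We have shown that
$$
M(U) = S \otimes_{H^*(BV)} H^*_V(Y^U)
$$
is a free graded $S$-module of rank~$b$, with basis in the same degrees as
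a basis of $H^*(Y^U)$.  Let $\delta_U \in S$ be the determinant of the
restriction map $M(1) \to M(U)$ with respect to homogeneous bases.  It has
the following properties.
\begin{enumerate}
\item
It is homogeneous of degree $\sigma(1) - \sigma(U)$, because source and
target have the same rank.
\item
It divides~$\delta_V$, because $M(1) \to M(V)$ factors through $M(U)$.
\item
Its image in $H^*(BU)/\sqrt0$ divides a power of~$e_U$, because base change
along $H^*(BV) \to H^*(BU)$ turns $H^*_V(Y) \to H^*_V(Y^U)$
into~\eqref{eq:resU}.
\end{enumerate}

By~(3), $\delta_V$ is a nonzero scalar times a product of linear forms
$\beta(x)$, with $x \in H^1(BV)$.  Let $\cH$ be the set of kernels of the
homomorphisms~$x$ that occur.  By~(1) there are at most
$(\sigma(1) - \sigma(V))/2 \le w_p(X)/2$ of them.  The normalizer acts
compatibly on $S$, $M(1)$ and $M(V)$, so it preserves the ideal generated
by~$\delta_V$, and therefore also the set~$\cH$.

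Let $K$ be the intersection of the hyperplanes in~$\cH$.  By~(2),
$\delta_K$ is a scalar times a product of linear forms that restrict to
zero on~$K$.  By~(3) its restriction to~$K$ is nonzero.  So there are no
such factors, and $\sigma(K) = \sigma(1)$ by~(1).  Now apply
Lemma~\ref{lem:monotone}.
\end{proof}

\section{The simple group case}
\label{sec:simple}

We refer to~\cite{GLS98} for the structure of groups of Lie type.  For
$p\ge5$, a finite simple group of Lie type in characteristic~$p$ is the
quotient~$G$ of a group $\mathbf{G}^F$ by its center.  Here $\mathbf{G}$ is
a simply connected simple algebraic group over~$\bar\bF_p$, with root
system~$\Phi$, and $F$ is the composite of a $p^f$-th power Frobenius map
and a (possibly trivial) graph automorphism.  If $\mathbf{U}$ is the
subgroup generated by the positive root groups, then $P = \mathbf{U}^F$
maps isomorphically to a $p$-Sylow subgroup of~$G$.  It is abelian only
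when $\Phi$ has type~$A_1$, in which case $G = PSL_2(p^f)$.

The next lemma is proved by the weight argument of
Quillen~\cite[\S11]{Qui72}.

\begin{lemma} \label{lem:vanishing}
Let $G$ be as above, and let $h$ be the largest height of a root in~$\Phi$.
Then $H^i(BG) = 0$ for $0 < i < (p-1)/(2h)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the sum of the positive coroots, viewed as a cocharacter.
It is invariant under graph automorphisms, so $\lambda(t) \in \mathbf{G}^F$
for $t \in \bF_p^\times$.  The element $\lambda(t)$ acts on the root groups
of height~$j$ as multiplication by~$t^{2j}$.  The filtration of
$\mathbf{U}$ by height therefore induces a central series
$P = P_1 \supset \dots \supset P_{h+1} = 1$ such that $P_j/P_{j+1}$ is an
$\bF_p$-vector space on which $\lambda(t)$ acts as the scalar~$t^{2j}$.

By the Lyndon--Hochschild--Serre spectral sequences, each character of
$\bF_p^\times$ that occurs in $H^i(BP)$ also occurs in degree~$i$ of
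$\bigotimes_j H^*(B(P_j/P_{j+1}))$.  For $i>0$ it thus has the form
$t \mapsto t^{-m}$ with $0 < m \le 2hi$.  In the stated range these
characters are nontrivial.  The lemma follows, since $H^i(BG)$ injects into
the $\bF_p^\times$-invariants of $H^i(BP)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}(a)]
Choose $N$ with $w_p(X) + t_p(X) \le N$ for all primes~$p$.  By
Theorem~\ref{thm:rank}, a group that acts faithfully on~$X$ has $p$-rank at
most~$N$ for every~$p$.  The $2$-rank of the alternating group $A_n$ tends
to infinity with~$n$.  The $p$-rank of a simple group of Lie type over
$\bF_{p^f}$ tends to infinity with~$f$ and with the rank of the root system,
uniformly in~$p$, see~\cite[\S3.3]{GLS98}.  By the classification of the
finite simple groups it is thus enough to fix~$\Phi$ and prove the
following: if $p$ is sufficiently large in terms of $X$ and~$\Phi$, and
$G$ is a simple group of Lie type with root system~$\Phi$ and
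characteristic~$p$ that acts faithfully on~$X$, then $G = PSL_2(p)$.

Finite groups of automorphisms of $H_*(X; \bZ)$ have bounded order, by
Minkowski's theorem.  So for large~$p$ the simple group~$G$ acts trivially
on $H_*(X; \bZ)$.  For large~$p$ this group has no $p$-torsion, so $G$ also
acts trivially on $H^*(X)$.  By Lemma~\ref{lem:vanishing} we may assume
that $H^i(BG) = 0$ for $0 < i \le \dim(X) + 1$.  The Serre spectral sequence
then shows that $H^*_G(X) \to H^*(X)$ is surjective.  Hence
Proposition~\ref{prop:hyperplanes} applies to each elementary abelian
$p$-subgroup~$V$.  The subgroup~$K$ that it provides acts trivially by
Proposition~\ref{prop:trivial}, so $K = 1$.  Taking $p > N$, we conclude
that each such~$V$ has an $N_G(V)$-invariant set~$\cH$ of fewer than $p/2$
hyperplanes, with trivial intersection.

Suppose first that $P$ is nonabelian.  The group $\mathbf{G}$ has a faithful
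representation whose dimension is bounded in terms of~$\Phi$, so $P$ has
exponent~$p$ when $p$ is large.  Choose a noncentral element~$g$ in the
second center of~$P$, and an element $u \in P$ with
$z = u g u^{-1} g^{-1} \ne 1$.  Then $z$ is central in~$P$, and
$V = \langle g, z \rangle \cong (C_p)^2$ is normalized by~$u$.  The
element~$u$ cyclically permutes the $p$ hyperplanes $\langle z^i g \rangle$.
None of them can lie in~$\cH$, so the only possible member of~$\cH$ is
$\langle z \rangle$.  The intersection then contains~$z$, which is a
contradiction.

Hence $G = PSL_2(q)$ with $q = p^f$.  Take $V = P \cong \bF_q$, on which the
normalizer acts through the group of squares in~$\bF_q^\times$.  The full
group $\bF_q^\times$ acts transitively on the $(q-1)/(p-1)$ hyperplanes.
If $f\ge2$, each orbit of the normalizer therefore has at least $(p+1)/2$
elements.  Then $\cH$ is empty and the intersection is~$V$, which is again
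a contradiction.  Thus $f=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}(b)]
Let $G = PSL_2(p)$ and $B = B\Aut_1(S^3)$.  The space~$B$ is simply
connected and of finite type, and $BG$ is rationally acyclic.  By the
arithmetic square, any collection of maps $\phi_\ell \: BG \to
B^\wedge_\ell$, one for each prime~$\ell$, comes from a map $BG \to B$.  It
suffices to choose $\phi_\ell$ so that its restriction to each subgroup of
order~$\ell$ is essential.  We detect this by the Stiefel--Whitney classes
for $\ell=2$, and for $\ell$ odd by the Wu class~$q_1$, defined by
$\mathcal{P}^1(U) = q_1 U$ on the Thom class~$U$.

Suppose that $\ell \ne p$.  Friedlander and Mislin~\cite{FM84} construct a
mod~$\ell$ cohomology equivalence from $BPGL_2(\bar\bF_p)$ to
$BPGL_2(\bC) \simeq BSO(3)$.  Let $\phi_\ell$ be the composite
$$
BG \longto BPGL_2(\bar\bF_p) \longto BSO(3)^\wedge_\ell
	\longto BSO(4)^\wedge_\ell \longto B^\wedge_\ell \,.
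$$
Let $C \subset G$ have order~$\ell$.  The Brauer lift~\cite{Qui71b} of the
adjoint representation of $PGL_2(\bar\bF_p)$ restricts to a nontrivial
complex representation of~$C$, which has a nonzero mod~$\ell$ Chern class
in positive degree.  Hence $H^{>0}(BSO(3); \bF_\ell) \to H^*(BC; \bF_\ell)$
is nonzero.  For $\ell = 2$ this means that some Stiefel--Whitney class
restricts nontrivially.  For $\ell$ odd it means that the Pontryagin
class~$p_1$ restricts nontrivially, and then so does
$q_1 = p_1^{(\ell-1)/2}$.

Now let $\ell = p$, and let $N = C_p \rtimes A$ be the normalizer of a
$p$-Sylow subgroup, with $A$ cyclic of order $(p-1)/2$.  Since the Sylow
subgroup is abelian, $BN \to BG$ is a mod~$p$ homology equivalence, so it is
enough to define $\phi_p$ on~$BN$.  The space $B^\wedge_p$ classifies
oriented fibrations with fiber $(S^3)^\wedge_p$, see~\cite{May80}.  Let
$\chi \: N \to A \to \bZ_p^\times$ be the Teichm{\"u}ller lift of the action
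on~$C_p$.  The extensions of discrete groups
$$
\bZ_p \overset{p}\longto \bZ_p \rtimes_\chi A \longto N
\qquad\text{and}\qquad
\bZ_p \longto \bZ_p \rtimes_{\chi^{-1}} N \longto N
$$
give two fibrations over $BN$ with fiber $K(\bZ_p, 1) = (S^1)^\wedge_p$, and
with monodromy $\chi$ and $\chi^{-1}$, respectively.  The fiberwise
$p$-completion of their fiberwise join has fiber $(S^3)^\wedge_p$ and
monodromy $\chi \chi^{-1} = 1$.  Let $\phi_p$ classify it.  Over $BC_p$ this
fibration is the fiberwise completion of the sphere bundle of
$L \oplus \bC$, for a nontrivial character~$L$.  Its Wu class
$c_1(L)^{p-1}$ is nonzero.  All subgroups of order~$p$ in~$G$ are conjugate,
so $\phi_p$ is essential on each of them.
\end{proof}

\end{document}
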